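\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Ex}[Def]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\WP}{\mathrm{WP}}

\begin{document}
\title[Periods and stability conditions]{Periods, stability conditions and Weil--Petersson geometry on wrapped Fukaya categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
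We prove that the periods of a square integrable, nowhere vanishing algebraic volume form on a smooth affine variety are the central charge of a Bridgeland stability condition on its wrapped Fukaya category.
This applies to the complement of an ample divisor in any projective Calabi--Yau manifold, and there the potential of Fan, Kanazawa and Yau is the classical Weil--Petersson potential.
For a very general Calabi--Yau hypersurface in a smooth toric Fano variety, we deduce a family of stability conditions over the universal cover of the whole mirror parameter space, with the predicted metric.
\end{abstract}

\maketitle

\section{Introduction}
This article constructs Bridgeland stability conditions on Fukaya categories out of holomorphic volume forms, in every dimension and at every point of moduli.

Mirror symmetry predicts that a holomorphic volume form $\Omega$ on a Calabi--Yau manifold $Y$ determines a stability condition on its Fukaya category, with central charge $Z(L)=\int_L\Omega$ \cite{Bri3,Joy}.
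Guided by this prediction, Fan, Kanazawa and Yau \cite{FKY} defined a potential $K_\WP$ on a locus $\Stab^+$ of stability conditions.
They conjectured that the stringy K\"ahler moduli space of a mirror $X$ embeds in $\Aut\backslash\Stab^+(X)/\C$, and that $K_\WP$ gives the Weil--Petersson metric on the moduli space of $Y$.
They checked this for elliptic curves and certain abelian surfaces.

Both statements are global, and therein lies the difficulty.
On the algebraic side, stability conditions now exist on all smooth projective varieties \cite{Li}, and Gepner points are constructed in \cite{ALT,OAI}, but these results concern particular regions of moduli.
On the symplectic side, the prediction is a theorem of Haiden, Katzarkov and Kontsevich \cite{HKK} for punctured curves. It is also known for certain 3-Calabi--Yau categories attached to curves \cite{BS,Hai}. We refer to \cite{HKKP} for the general program.
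Our main result has no restriction on the dimension and does not assume that a mirror exists.

\begin{Thm}[Theorems \ref{main}, \ref{WP}]\label{introA}
Let $U$ be a smooth affine variety of dimension $n\ge1$, and let $\Omega$ be a square integrable, nowhere vanishing algebraic $n$-form on $U$.
The derived wrapped Fukaya category $\WW(U)$, graded by $\Omega$, has a stability condition with central charge
$$
Z(L)=\int_L\Omega ,
$$
satisfying the support property on the whole Grothendieck group.
In families these stability conditions are holomorphic and equivariant for the monodromy. They lie in $\Stab^+$, and
$$
K_\WP=-\log\Big(\ii^{n^2}\int_U\Omega\wedge\overline\Omega\Big).
$$
\end{Thm}

For example, $U$ can be the complement of an ample divisor in any projective Calabi--Yau manifold. Mirror symmetry then gives the following, for any number of K\"ahler parameters.

\begin{Thm}[Theorem \ref{toric}]\label{introB}
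Let $X$ be a very general anticanonical hypersurface in a smooth toric Fano variety.
The universal cover of the whole parameter space of the mirror family maps holomorphically to $\Stab^+(X)$.
The central charges are the mirror periods, and $K_\WP$ pulls back to the Weil--Petersson potential of the mirror.
\end{Thm}

The proof of Theorem \ref{introA} passes through the exponential periods $\int e^{-\lambda W}\Omega$ of a Lefschetz pencil $W$.
For large $\lambda$ they define stability conditions glued from thimbles, as in the picture of \cite{HL,KRZ}; the $A_2$ local model is that of \cite{BQS}.
An argument in the manner of Hartogs shows that the logarithm of the radius down to which this family continues is subharmonic in $W$. Homogeneity then forces the radius to be zero.
Finally we let $\lambda\to0$.
Limits with massless objects are studied in \cite{BPPW,HJR}. Here we deduce the existence of the limit, and its support property, from the Picard--Fuchs equation, by an estimate modelled on Simpson's estimate for Higgs fields \cite{Sim}.

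We do not show that stable objects are represented by special Lagrangians, and we do not treat the Fukaya category of the closed manifold. In Theorem \ref{introB} we do not prove that the map descends to an embedding in the double quotient, so that part of the conjecture of \cite{FKY} is not settled here.

\subsection*{Structure of article}
Section \ref{sec:stab} contains the maximum principle and the limit theorem, for arbitrary triangulated categories.
Section \ref{sec:FS} constructs stability conditions on Fukaya--Seidel categories.
Theorems \ref{introA} and \ref{introB} are proved in Sections \ref{sec:WP} and \ref{sec:mirror}.

\subsection*{Notation and conventions}
We work over $\C$ and write $\ii=\sqrt{-1}$. The letters $c,C$ denote positive constants, and HN stands for Harder--Narasimhan.
Fukaya categories are homotopy categories of twisted complexes.
A grading of a Lagrangian $L$ is a real lift of $\frac1\pi\arg\Omega|_L$.
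We follow the conventions of \cite{Joy}, which are opposite to those of \cite{GPS2,Sei}. Thus $[1]$ raises the grading by one, and $\Hom(L,L')$ is computed by wrapping $L'$ positively.

\section{Bridgeland stability conditions}\label{sec:stab}

\subsection{Maximum principle}
A stability condition $\sigma=(Z,\PP)$ on a triangulated category $\DD$ \cite{Bri} is required to satisfy the support property for a lattice $\Lambda$: the charge $Z$ factors through $\Lambda$, and $\|E\|\le C|Z(E)|$ for semistable $E$. We call $C$ a support constant.
Unless stated otherwise, $K_0(\DD)$ is finitely generated and $\Lambda$ is its quotient by torsion.
We write $\phi^\pm(E)$ for the extreme phases of $E$ and $m(E)$ for its mass.
We use the following standard facts \cite{Bay,Bri,Bri2}.
\begin{itemize}
\item[(S1)] The map $\sigma\mapsto Z$ is a local homeomorphism, with an inverse on a ball whose radius depends only on a support constant. Stability of an object is an open condition, and $\phi^\pm(E)$ and $m(E)$ are continuous.
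\item[(S2)] Semistable objects of bounded mass have finitely many classes. Given $\sigma$ and $M$, if $\sigma'$ is close to $\sigma$, then every $\sigma'$-semistable object of mass at most $M$ is $\sigma$-semistable.
\end{itemize}
The last assertion holds because the $\sigma$-HN factors have nearly equal phases and finitely many possible classes.

\begin{Lem}\label{extremal}
Let $\sigma_x$ be a continuous family over a compact metric space $K$. Let $f:K\times\Lambda_\C\to\R$ be continuous, and convex in the second variable. For $\tau>0$, the function
$$
f\big(x,[E]/Z_x(E)\big)-\tau\log|Z_x(E)|
$$
attains a maximum on the pairs $(x,E)$ with $E$ $\sigma_x$-semistable. At a maximum, $E$ is stable.
\end{Lem}
\begin{proof}
The first term is bounded by the support property, so a maximizing sequence $(x_k,E_k)$ has bounded mass.
We may assume that $x_k\to x$ and that $[E_k]$ is constant. By (S2), $(x,E_k)$ is a maximum for large $k$.
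If $E$ is strictly semistable, then $[E]/Z_x(E)$ is a convex combination of the corresponding vectors of its stable factors. These have smaller mass, so one of them gives a larger value.
\end{proof}

Since $E$ stays stable near $x$, we can apply the second derivative test at an interior maximum.
Masses are bounded below, so an upper bound for $f$ at the maxima, valid for all small $\tau$, holds for all semistable objects.

\begin{Cor}\label{maxp}
For a holomorphic family over a closed disc, a support constant valid on the boundary is valid everywhere.
\end{Cor}
\begin{proof}
For $\ell\in\Lambda_\C^\vee$, apply Lemma \ref{extremal} to $f=\Re\ell+\tau|x|^2$. For fixed $E$ the function to be maximized is strictly subharmonic, so the maximum lies on the boundary. Let $\tau\to0$ and take the supremum over $\|\ell\|=1$.
\end{proof}

\subsection{Regular degenerations}
\begin{Def}\label{regdeg}
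A regular degeneration with monodromy $w\in\Aut(\DD)$ is a holomorphic family $\sigma_x$, defined for $\Re x\ll0$, such that:
\begin{enumerate}
\item $\sigma_{x-2\pi\ii}=w^{-1}\sigma_x$, so that $\phi^\pm_{x-2\pi\ii}(E)=\phi^\pm_x(wE)$;
\item $Z_x=Z_\infty+\sum_{\alpha,j}e^{\alpha x}x^jf_{\alpha,j}(e^x)$, a finite sum with real $\alpha>0$, integers $j\ge0$, and $f_{\alpha,j}$ holomorphic at $0$.
\end{enumerate}
The family, $Z_\infty$ and the $f_{\alpha,j}$ may depend holomorphically on a parameter $b$ near $b_0$.
\end{Def}

All estimates below hold for $\Re x\ll0$, uniformly for $b$ near $b_0$.

We first need a differential equation.
Let $(\mathcal O,\mathfrak m)$ be the ring of convergent power series in $e^x$ and $b-b_0$. Let $\mathcal F$ be a finitely generated $\mathcal O$-module of sums as in (2) which is stable under $\partial_x$ and contains $Z_x-Z_\infty$. Let $\mathcal M\subset\mathcal F$ be generated by the derivatives $Z',Z'',\dots$.
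By the Artin--Rees lemma, $\mathcal M/\mathfrak m\mathcal M$ is a subquotient of some $\mathcal F/\mathfrak m^k\mathcal F$, so $\partial_x$ acts on it with positive eigenvalues.
Let $r$ be its dimension. (If $r=0$, then $Z$ is constant and the next proposition is trivial.) By Nakayama's lemma, the vector $y=(Z',\dots,Z^{(r)})$ satisfies $y'=Ay$, where $A$ is a companion matrix over $\mathcal O$ whose value $A_0$ at the origin has positive eigenvalues.
Integrating from $-\infty$ gives
\begin{equation}\label{ZZ}
|Z_x(\gamma)-Z_\infty(\gamma)|\le C|y_x(\gamma)|\qquad(\gamma\in\Lambda).
\end{equation}
For semistable $E$ put $v=y_x(E)/Z_x(E)\in\C^r$. Then $v_1=\partial_x\log Z_x(E)$ and $v'=(A-v_1)v$.

\begin{Prop}\label{sector}
There are $c,C,\delta>0$ such that the following hold, with $\varepsilon(x)=Ce^{\delta\Re x}$.
\begin{enumerate}
\item Every $\sigma_x$-semistable object satisfies $|v|\le C$ and
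\begin{equation}\label{sec-est}
c|v|\le\Re(e^{\ii\alpha}v_1)+\varepsilon(x)\qquad\text{for }|\alpha|\le5\pi/12 .
\end{equation}
\item If $\Im(x-x')\ge\frac12|\Re(x-x')|$, then $\phi^+_{x'}(E)\le\phi^+_x(E)+\varepsilon(x)+\varepsilon(x')$ for all $E\ne0$.
\end{enumerate}
This remains true if Definition \ref{regdeg}(1) holds only up to a constant rotation of phases.
\end{Prop}
\begin{proof}
We first bound $v$ at a point $x_0$. On $|x-x_0|\le1$ put $\eta=\eta_0(1-|x-x_0|^2)$ and $u_k=\eta^kv_k$, and apply Lemma \ref{extremal} to $f=|u|^2$. On the boundary $f=0$. At an interior maximum,
$$
0\ge\eta^2\partial\bar\partial|u|^2=\sum_k\big|\eta^{k+1}v_k'+2k(\partial\eta)u_k\big|^2-\sum_k2k\eta_0^2|u_k|^2 .
$$
Hence $|(J-u_1)u|\le C\eta_0|u|$, where $Ju=(u_2,\dots,u_r,0)$.
For small $\eta_0$ this forces $|u|\le1$.
Otherwise, letting $\eta_0\to0$, a limit $e$ of the vectors $u/|u|$ would be an eigenvector of $J$ whose eigenvalue $\lim u_1$ has modulus at least $|e_1|$. But the only eigenvalue of $J$ is $0$, and its unit eigenvectors have $|e_1|=1$.
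Thus $|v|\le C_0$ on a half-plane $\Re x\le x_1$.

Put $\psi(v)=c|v|-\Re(e^{\ii\alpha}v_1)$. Choose $c<1$ so small that $\psi(\beta,\beta^2,\dots,\beta^r)<0$ for all eigenvalues $\beta$ of $A_0$ and all $|\alpha|\le5\pi/12$.
If $\delta$ and $A-A_0$ are small, then
\begin{equation}\label{eigen}
0<|v|\le C_0,\quad c|(A-v_1)v|^2\le2\delta^2|v|^2\quad\Longrightarrow\quad\psi(v)<0 .
\end{equation}
Indeed, along a convergent sequence of counterexamples, $v/|v|$ tends to an eigenvector of $A_0$ with eigenvalue $\beta=\lim v_1$. Since $\beta\ne0$, it follows that $v\to(\beta,\dots,\beta^r)$.
Decrease $x_1$ so that (\ref{eigen}) holds, and on the strip $-T\le\Re x\le x_1$ put
$$
h=3C_0\big(e^{\delta(\Re x-x_1)}+e^{-\delta(\Re x+T)}\big).
$$
The set of values $(|Z_x(E)|,v)$ is periodic in $x$, so Lemma \ref{extremal} applies to $f=\psi-h$ on the whole strip.
Suppose that $f>0$ at the maximum. Then the point is interior, $v\ne0$, and
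$$
\frac{c|v'|^2}{4|v|}\le\partial\bar\partial\psi\le\partial\bar\partial h=\frac{\delta^2h}4<\frac{\delta^2\psi}4\le\frac{\delta^2|v|}2 .
$$
This contradicts (\ref{eigen}). So $\psi\le h$, and $T\to\infty$ gives (1).

By (S2), the HN factors of $E$ at points near $x$ are $\sigma_x$-semistable, have finitely many classes, and refine the HN filtration at $x$. The Dini derivatives of $\phi^+(E)$ along a path are therefore bounded by the derivatives of the phases of semistable objects.
In the directions $\xi=\pm2-\ii$ these equal
$$
\tfrac1\pi\Im(\xi v_1)=-\tfrac1\pi\Re\big((1\pm2\ii)v_1\big),
$$
which is at most $\varepsilon(x)$ by (\ref{sec-est}).
Join $x$ to $x'$ by a segment of direction $-2-\ii$ followed by one of direction $2-\ii$. Integrating, and enlarging $C$, we obtain (2).
\end{proof}

We call $E$ \emph{light} if $\phi_x^+(w^kE)\to-\infty$ as $k\to\infty$. This does not depend on $x$ or $b$, and light objects form a thick subcategory.

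\begin{Lem}\label{light}
The mass $m_x(E)$ is bounded as $x\to-\infty$ along $\R$. If $E$ is light, then $Z_\infty(E)=0$.
\end{Lem}
\begin{proof}
We differentiate sums over HN factors as above. In the direction $-1$, the logarithmic derivative of each term of the mass is $-\Re v_1\le\varepsilon(x)$, and $\varepsilon$ is integrable.

Now follow the ray $x-s(1+\ii)$, and let $M=\sum_j|Z(E_j)|e^{-\pi\phi(E_j)/2}$, where the $E_j$ are the HN factors. The logarithmic derivative of each term is $-\frac12\Re((1+3\ii)v_1)$, so $M$ is bounded by (\ref{sec-est}).
If $E$ is light, then $\phi^+(E)\to-\infty$ along the ray, by Proposition \ref{sector}(2) applied from the point $x-2\pi\ii k$ with $k=\lfloor s/4\pi\rfloor$.
Hence $|Z(E)|\le Me^{\pi\phi^+(E)/2}\to0$. On the other hand $Z(E)\to Z_\infty(E)$.
\end{proof}

\subsection{Limit theorem}
\begin{Thm}\label{limit}
Let $\sigma_x$ be a regular degeneration and $\KK\subset\DD$ a thick subcategory of light objects. Suppose that there is a natural transformation $\nu:\mathrm{id}\to w$ whose cones lie in $\KK$.
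Then $Z_\infty$ is the central charge of a stability condition on $\DD/\KK$, which depends holomorphically on $b$.
For $\Re x\ll0$, its semistable objects of phase $\phi$ lift to $\PP_x[\phi-1,\phi+1]$.
\end{Thm}
\begin{proof}
Let $Q$ be the quotient functor. By Lemma \ref{light}, $Z_\infty$ descends to $K_0(\DD/\KK)$.

\emph{Step 1.} We claim that
\begin{equation}\label{vanish}
\phi^-_x(E)>\phi^+_{x'}(F)+\varepsilon(x)+\varepsilon(x')\quad\Longrightarrow\quad\Hom(QE,QF)=0 .
\end{equation}
Represent a morphism by a roof $E\to F'\leftarrow F$ whose second arrow has fibre $G\in\KK$.
For $k\gg0$ the map $\nu^k:G\to w^kG$ vanishes, because $G$ is light. So $\nu^k:F\to w^kF$ factors through $F'$.
Proposition \ref{sector}(2), applied to $x'$ and $x-2\pi\ii k$, gives $\Hom(E,w^kF)=0$ for $k\gg0$. As $Q\nu^k$ is invertible, the claim follows.

\emph{Step 2.} Fix a small $\eta_0$ and let $\eta\le\eta_0$. Call $E\in\DD/\KK$ \emph{$(\phi,\eta)$-thin} if it lifts to $\PP_x[\phi-\eta,\phi+\eta]$ for some $x$ with $\varepsilon(x)\le\eta$.
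Suppose that this holds, that $\varepsilon(x')\le\eta$, and that $F$ is any lift of $E$. We claim that the $\sigma_{x'}$-truncation of $F$ to $[\phi-3\eta,\phi+3\eta]$ is again a lift.

Let $F_1\to F\to F_2$ be the truncation triangle with $\phi^+_{x'}(F_2)<\phi-3\eta$. By (\ref{vanish}) the map $QF\to QF_2$ is zero, so $QF_2[-1]$ is a retract of $QF_1$. But $\Hom(QF_1,QF_2[-1])=0$ by (\ref{vanish}), and so $QF_2=0$. The upper truncation is dual.

\emph{Step 3.} We claim that a nonzero $(\phi,\eta)$-thin object satisfies
\begin{equation}\label{thin}
0\ne Z_\infty(E)\in\R_{>0}e^{\ii\pi\psi(E)},\qquad|\psi(E)-\phi|\le C_1\eta,\qquad\|E\|\le C_1|Z_\infty(E)|
\end{equation}
for some $\psi(E)\in\R$, with $C_1\ge1$ independent of $E,\phi,\eta$.
On the vertical line $\varepsilon(x)=\eta$, minimize
$$
\Re\big((1-\ii)e^{-\ii\pi\phi}Z_x(F)\big)
$$
over the pairs $(x,F)$ such that $F\in\PP_x(\phi-4\eta,\phi+4\eta)$ lifts $E$.
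Each HN factor contributes a positive amount comparable to its mass. By Step 2 we may take a minimizing sequence $(x_k,F_k)$ with phases within $3\eta$ of $\phi$.
Since $Qw\cong Q$, we may also assume that $0\le\Im x_k\le2\pi$, that $x_k\to x$, and that $[F_k]$ is constant. Then $(x,F)$ is a minimum, where $F=F_k$ with $k$ large.

The condition on the phases is open, so the derivative in $\Im x$ vanishes. If $m_j,\phi_j,v^{(j)}$ belong to the HN factors of $F$, this says
$$
\sum_jm_j\Re\big(e^{\ii\pi(1/4+\phi_j-\phi)}v_1^{(j)}\big)=0 .
$$
By (\ref{sec-est}) we get $c|y_x(F)|\le\eta\,m_x(F)$. By (\ref{ZZ}), $|Z_\infty(E)-Z_x(F)|\le C\eta\,m_x(F)$.
This proves the first two assertions of (\ref{thin}).
For the third, note that $E$ is also $(\phi,\eta_0)$-thin. For $\eta=\eta_0$ the point $x$ lies in a fixed compact segment, on which $\|F\|\le Cm_x(F)$.

\emph{Step 4.} Let $\PP(\phi)$ consist of the objects that are $(\phi,\eta)$-thin for all $\eta$. It is additive by Step 2. The Hom-vanishing axiom follows from (\ref{vanish}). Compatibility with $Z_\infty$ and the support property follow from (\ref{thin}).

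Fix $M$. We claim that, for small $\eta$, every nonzero $(\phi,\eta)$-thin $E$ with $|Z_\infty(E)|\le M$ lies in $\PP(\psi(E))$.
For any $x$ with $\varepsilon(x)\le\eta$, lift $E$ to $\PP_x[\phi-3\eta,\phi+3\eta]$, and let $E_j$ be the nonzero images of the HN factors.
By (\ref{thin}) the $\psi(E_j)$ are within $C\eta$ of $\phi$. Hence $|Z_\infty(E_j)|\le2M$, and the $E_j$ have finitely many possible classes.
For small $\eta$ all $\psi(E_j)$ are therefore equal to $\psi(E)$. So $Q$ kills all factors whose phase is further than $C_1\varepsilon(x)$ from $\psi(E)$. Letting $\Re x\to-\infty$ proves the claim.

Now let $F\in\DD$ be arbitrary and let $x\to-\infty$ along $\R$. By Lemma \ref{light}, (\ref{ZZ}) and the bound on $v$, the nonzero images $E_j$ of its HN factors satisfy $\sum|Z_\infty(E_j)|\le M$, with $M$ independent of $x$.
They have finitely many possible classes, so the $\psi(E_j)$ are weakly decreasing for $x\ll0$.
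Grouping the factors with equal $\psi$ gives $(\psi,C_1\varepsilon(x))$-thin objects. By the claim, we obtain an HN filtration of $QF$.

\emph{Step 5.} The lifting assertion follows from Step 2. To prove continuity in $b$, fix $\eta$ and a point $x$ with $\varepsilon(x)\le\eta$.
An object of $\PP_{b'}(\phi)$ lifts to $\PP_{x,b'}[\phi-3\eta,\phi+3\eta]$. If $b'$ is close to $b$, it is therefore $(\phi,4\eta)$-thin for $b$. By (\ref{vanish}) it lies in $\PP_b[\phi-8\eta,\phi+8\eta]$.
So the slicing is continuous in $b$, while $Z_\infty$ is holomorphic.
\end{proof}

\section{Fukaya--Seidel categories}\label{sec:FS}

\subsection{Lefschetz pencils}
A \emph{triple} $(Y,D,\Omega)$ consists of a smooth projective variety $Y$ of pure dimension $n$, a simple normal crossing divisor $D$ which is the support of an effective ample divisor, and a holomorphic $n$-form on $Y$ without zeros on $U=Y\setminus D$.
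Every pair $(U,\Omega)$ as in Theorem \ref{introA} comes from a triple, since square integrable forms extend holomorphically.
A \emph{family} of triples over a connected complex manifold is a smooth projective family with a holomorphic relative form, in which $D$ has relative simple normal crossings and is the support of an effective relatively ample divisor.
The form $\Omega$ has a class in $H^n(Y,D)=H^n_c(U)$, so it has periods over noncompact Lagrangian branes.

Let $n\ge1$. Fix a section $s$ of an ample line bundle $\mathcal L$ with divisor $\sum m_iD_i$. Passing to a power, uniformly in a family by Matsusaka's theorem, we assume that all $m_i\ge2$, that $H^1(\mathcal L)=0$, and that $\mathcal L$ separates $3$-jets at any four points.
We call $g\in H^0(\mathcal L)$ \emph{Lefschetz} if its zero locus is transverse to all strata of $D$ and $W=g/s:U\to\C$ is Morse with distinct critical values. This is a nonempty Zariski open condition.
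The regular fibres $F_z=W^{-1}(z)$ then underlie a family of triples, with forms
$$
\Omega_z=\Omega/dW=\mathrm{Res}\,\frac{s\Omega}{g-zs}.
$$

We use the following known facts about a Lefschetz section.
\begin{itemize}
\item[(F1)] $W$ defines an exact Lefschetz fibration whose total space and fibres are deformation equivalent to the Stein manifolds $U$ and $F_z$ \cite{GP,McL,Sei}. Let $\DD(W)$ be the partially wrapped category of $U$, stopped at a fibre near $-\infty$. The categories $\WW(U)$ and $\DD(W)$, and the functors in (F3), are locally constant in families \cite{GPS1,GPS2,Syl}.
\item[(F2)] The thimbles over a distinguished system of paths form a full exceptional collection in $\DD(W)$, and Hurwitz moves act by mutations \cite{GPS2,Sei}. Hence $K_0(\DD(W))=H_n(U,\{\Re W\gg0\})$. If the path of a thimble $T'$ ends counterclockwise from that of $T$, then $\Hom^*(T,T')$ is their ordinary Floer cohomology.
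\item[(F3)] Let $\cup:\WW(F_z)\to\DD(W)$ take the product with an arc linking the stop, and let $\KK$ be the thick closure of its image. Stop removal gives $\DD(W)/\KK\cong\WW(U)$ \cite{GPS2}. Let $w$ drag the stop once counterclockwise. Then $\cup$ is spherical, and $w$ is the associated twist; in particular there is a natural transformation $\mathrm{id}\to w$ with cones in $\KK$ \cite[Theorem 1.3]{Syl}.
\end{itemize}
When the stop is dragged, $\cup E$ is carried along by parallel transport, and the tangent direction of the arc turns like $z$. Therefore
\begin{equation}\label{cup}
w(\cup E)\cong\cup(\mu E),
\end{equation}
where $\mu$ is the counterclockwise monodromy of $\WW(F_z)$ around a large circle, with gradings defined by $z\Omega_z$.

The goal of this section is the following.

\begin{Thm}\label{FS}
For every Lefschetz section, $\DD(W)$ has a stability condition with central charge $\int e^{-W}\Omega$. It depends holomorphically on the section and the triple.
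\end{Thm}

\subsection{Local models}
Let $g$ be Lefschetz and $h\in H^0(\mathcal L)$ general, and put $W_t=(g+th)/s$.
Then $h$ is Lefschetz. By a dimension count on jets, $g+th$ is Lefschetz except at finitely many $t_0$, where exactly one of the following occurs:
\begin{itemize}
\item[(a)] two Morse points have the same critical value;
\item[(b)] there is one critical point $p$ of type $A_2$;
\item[(c)] transversality fails at one point $p\in D$, where $h(p)\ne0$. In local coordinates $(x,y)$ at $p$ we have $s=x_1^{m_1}\cdots x_k^{m_k}$ and $g+t_0h=\sum\beta_ix_i+q(y)+O(|x|^2+|x||y|+|y|^3)$, with all $\beta_i\ne0$ and $q$ a nondegenerate quadratic form.
\end{itemize}
In case (c), put $\delta=t-t_0$, $G=g+th$ and $|m|=\sum m_i\ge2$.
The critical points solve $x_i\partial_iG=m_iG$ and $\partial_yG=0$. At $t_0$ the only solution on $D$ is $p$, where the Jacobian is a nonzero multiple of $1-|m|$. So exactly one critical point escapes to $D$.
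Substituting $x=\delta x'$ and $y=\delta^{1/2}y'$ gives
\begin{equation}\label{escape}
W_t=\delta^{1-|m|}\Big(\frac{h(p)+\sum\beta_ix_i'+q(y')}{\prod(x'_i)^{m_i}}+O(\delta^{1/2})\Big).
\end{equation}
The fraction has one critical point, which is Morse with nonzero critical value. Near it, $\Omega$ is a power of $\delta$ times a form with nowhere vanishing limit.

Let $t_0$ be one of these points, or a Lefschetz point of an arbitrary holomorphic family of sections and triples. Consider $\lambda W_t$ for Lefschetz $t$ near $t_0$ and large $\lambda\in\C$.
Group the $N$ critical values of $W_t$ into \emph{clusters} $a$ according to their limits at $t_0$, and choose a value $u_a$ in each.
Put $d_a=|\lambda|$, except that $d_a=|\lambda||\delta|^{1-|m|}$ for the escaping point. Then
$$
|\lambda(u_a-u_{a'})|\ge c\max(d_a,d_{a'})\qquad(a\ne a').
$$
Let $\DD_a$ be the Fukaya--Seidel category of $\lambda W_t$ over a small disc around the cluster. We define a stability condition $\sigma_a=(Z_a,\PP_a)$ on it.

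\emph{Morse clusters.} Here $\DD_a$ is generated by one thimble, or by two orthogonal ones. Declare each stable, with $Z_a$ the Gaussian leading term of $\int e^{-\lambda W_t}\Omega$. Its phase is the \emph{Laplace phase} $\theta-\frac1\pi\Im(\lambda u)$, where $u$ is the critical value and $\theta$ is the grading of the horizontal thimble at the critical point.

\emph{The $A_2$ cluster.} In coordinates near $p$ depending holomorphically on $t$,
$$
W_t=u(t)+z_1^3/3-\xi(t)z_1+z_2^2+\dots+z_n^2,\qquad\xi(t_0)=0 .
$$
Let $Z_a$ be the integral in this model, with the coefficient of $\Omega$ frozen at $p$.
The category $\DD_a$ is that of the $A_2$ quiver. Up to shift, its three indecomposables are the stabilizations of the arcs joining the three valleys of $e^{-\lambda z_1^3/3}$.
Up to signs and a common factor their charges are
$$
y_j(\zeta)=\omega^j\mathrm{Ai}(\omega^j\zeta),\qquad\omega=e^{2\pi\ii/3},\quad\zeta=\lambda^{2/3}\xi .
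$$
At $\zeta=0$, represent the arcs by the sides of an equilateral triangle, and give each side its grading minus $\frac1\pi\Im(\lambda u(t))$ as phase.
The two sides with charges $y_{\mp1}$ can be graded to form an exceptional pair $(E,F)$ with $\Hom^*(E,F)=\C$ in degree $0$ and $\phi(F)-\phi(E)=1/3$.

On the sector $|\arg(-\zeta)|\le\pi/3$ the functions $y_{\pm1}$ have no zeros, so these phases can be continued. Their difference is $f/\pi$, where $f=\arg(-y_1/y_{-1})$ is harmonic.
On the two edges, $f=\arg(1+\ii\,\mathrm{Bi}(|\zeta|)/\mathrm{Ai}(|\zeta|))\in[\pi/3,\pi/2)$.
At infinity, $f=\frac\pi2+\frac43\Re(-\zeta)^{3/2}+o(1)$.
Hence $f\ge\pi/3$ throughout.
So there is a unique stability condition for which $E$ and $F$ are stable with these phases. The cone of $E\to F$ is stable exactly when $f<\pi$, and its mass is then at least $c(m(E)+m(F))$.
On the edges all three objects are stable, so the families on the three rotated sectors fit together. This defines $\sigma_a$.

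In the interior of the sector, $E$ and $F$ are the horizontal thimbles, and for large $\zeta$ their phases approach the Laplace phases of the model. To check the real lift, move along the ray $\omega^j\zeta>0$. There $\arg y_j$ is constant, and the thimble passes through its saddle parallel to the corresponding side of the triangle.

\subsection{Gluing}
Call an indecomposable of $\DD_a$ \emph{normalized} if the grading used above lies in $[0,1)$.
Call a direction $\vartheta\in(-\pi,\pi)$ \emph{good} if it makes an angle greater than $\kappa$ with every line joining two of the points $\lambda u_a$. Here $\kappa=\kappa(N)>0$ is so small that every interval of length $\pi/12$ contains a good direction.
Extending paths along the ray of good direction $\vartheta$ gives a fully faithful functor $\iota_a^\vartheta:\DD_a\to\DD(\lambda W_t)$. By (F2) we have the following.
\begin{itemize}
\item[(G1)] Let $\vartheta<\vartheta'$. Then $\Hom^*(\iota_a^\vartheta E,\iota_{a'}^{\vartheta'}F)$ equals $\Hom^*(E,F)$ if $a=a'$. It vanishes if the two rays, thickened to the width of the clusters, are disjoint.
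\item[(G2)] For $\vartheta\in(0,\pi)$, write $a'\succ a$ if $\lambda u_{a'}$ lies to the right of the line $\lambda u_a+\R e^{\ii\vartheta}$. The subcategory $\DD_{\succeq a}$ generated by the $\iota_{a'}^{\vartheta'}\DD_{a'}$ with $a'\succeq a$ is independent of the good direction $\vartheta'\in[\vartheta-\pi,\vartheta]$, and so is the identification $\DD_{\succeq a}/\DD_{\succ a}\cong\DD_a$. The quotient functor has left adjoint $\iota_a^{\vartheta-\pi}$ and right adjoint $\iota_a^\vartheta$.
\end{itemize}

\begin{Lem}\label{estimates}
Let $Z=\int e^{-\lambda W_t}\Omega$, and let $E\in\DD_a$ and $F\in\DD_{a'}$ be normalized indecomposables.
\begin{enumerate}
\item The spaces $\Hom^*(\iota_a^\vartheta E,\iota_{a'}^{\vartheta'}F)$ have uniformly bounded dimensions and degrees.
\item Fix $\eta>0$. Let $t$ be close to $t_0$, let $|\lambda|$ be large, and let $\vartheta$ be good with $|\vartheta|\le\pi/8$. Then $|Z(\iota_a^\vartheta E)|\le e^{-\Re(\lambda u_a)+\eta d_a}$. If $E$ is $\sigma_a$-stable, then
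$$
\big|Z(\iota_a^\vartheta E)/Z_a(E)-1\big|\le\eta,\qquad\big|\log|Z_a(E)|+\ii\pi\phi(E)+\lambda u_a\big|\le\eta d_a .
$$
\end{enumerate}
\end{Lem}
\begin{proof}
The data $(t,\lambda/|\lambda|,\vartheta,\vartheta')$ range over a globally subanalytic set. By definable triviality \cite{DM}, it is a union of finitely many cells on which the fibration and the paths are topologically trivial and the gradings vary by a bounded amount. This proves (1).

For the same reason, the classes in (2) are represented by subanalytic families of chains in the compact manifold $Y$, so the integrals of $|\Omega|$ over them are uniformly bounded. This gives the upper bound.
Such a chain can be taken to consist of a standard contour in the local chart and a part on which $\Re\lambda(W_t-u_a)\ge cd_a$. The second part contributes $O(e^{-\Re(\lambda u_a)-cd_a})$.

At a Morse point the local part is $Z_a(E)(1+O(d_a^{-1}))$, and $|Z_a(E)e^{\lambda u}|$ lies between two powers of $d_a$. For the escaping point we use the chart (\ref{escape}) and the inequality $|\delta|^{-1}\le d_a$.

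At the $A_2$ point, each of the two objects attached to a sector has $|\arg\omega^j\zeta|\le2\pi/3$. Its steepest descent contour has a single dominant saddle for large $\zeta$, so the integral of the absolute value of the integrand is $O(|Z_a|)$. For bounded $\zeta$ this holds by compactness.
Freezing the coefficient of $\Omega$ thus causes a relative error $O(|t-t_0|^{1/2}+|\lambda|^{-1/3})$. The same follows for the third object, when it is stable, from the lower bound on its mass.
The last inequality holds because $\log y_j=O(1+|\lambda||\xi|^{3/2})$ for stable objects.
\end{proof}

\begin{Prop}\label{glue}
There is a $\lambda_1$ such that, for all Lefschetz $t$ near $t_0$ and $|\lambda|\ge\lambda_1$, the category $\DD(\lambda W_t)$ has a stability condition with central charge $Z$. It is continuous in $(t,\lambda)$, and some $\PP(\phi,\phi+1]$ has finite length and $N$ simple objects.
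For fixed $t$ and $|\lambda|\gg0$ it does not depend on $t_0$ or on the family.
\end{Prop}
\begin{proof}
Fix $\eta$ small in terms of $N$ and $c$. Choose a \emph{cut}, by which we mean a number $\phi$ at distance greater than $1/10N$ from the phases of all $\sigma_a$-semistable objects.

\emph{Step 1: the heart.} For good directions with $\vartheta\le0\le\vartheta'$ and $\vartheta\ne\vartheta'$, we claim that
\begin{equation}\label{orth}
\Hom\big(\iota_a^\vartheta\PP_a(>\phi),\iota_{a'}^{\vartheta'}\PP_{a'}(\le\phi)\big)=0 .
\end{equation}
By (G1) we may assume that $a\ne a'$ and that the rays meet. As both directions are good, $\lambda(u_a-u_{a'})$ then has argument in $[\kappa,\pi-\kappa]$.
Suppose that $E[i]$ is stable of phase greater than $\phi$ and $F[j]$ is stable of phase at most $\phi$, with $E,F$ normalized. Lemma \ref{estimates}(2) gives
$$
\pi(j-i)\le-\Im\lambda(u_a-u_{a'})+\eta(d_a+d_{a'})\ll0 .
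$$
So (\ref{orth}) follows from Lemma \ref{estimates}(1).

For good $\vartheta\in(0,\pi)$, glue the hearts $\PP_a(\phi,\phi+1]$ along the filtration (G2), as in \cite[1.4]{BBD}.
The two halves of the resulting bounded t-structure are generated under extensions by the $\iota_a^{\vartheta-\pi}\PP_a(>\phi)$ and by the $\iota_a^\vartheta\PP_a(\le\phi)$.
By (\ref{orth}), its heart $\mathcal A_\phi$ does not depend on $\vartheta$.
It has finite length, and its simple objects are the intermediate extensions of the local ones.

\emph{Step 2: the central charge.} Choose good directions $\vartheta_0\in[-\frac\pi8,\frac\pi8]$, $\vartheta_1\in[\frac\pi4,\frac\pi3]$ and $\vartheta_2\in[\frac{2\pi}3,\frac{3\pi}4]$. Decompose $K_0=\bigoplus\iota_a^{\vartheta_0}K_0(\DD_a)$.
The class of a simple object $S$ has uniformly bounded components.
Indeed, an intermediate extension is formed in at most $N$ steps, each taking the cone of a map from a truncation of a component in one $\DD_{a'}$ \cite[1.4.23]{BBD}. The truncations of an indecomposable of $\DD_{a'}$ have at most two summands. So Lemma \ref{estimates}(1) bounds the number of thimbles used at each step.

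For $j=1,2$, let $a_j(S)$ be the least cluster, in the order defined by $\vartheta_j$, in which $[S]$ has a nonzero component.
By (G2) this component is the class of the local simple object from which $S$ is extended. So each cluster $a$ occurs $\operatorname{rank}K_0(\DD_a)$ times as $a_1(S)$, and equally often as $a_2(S)$.
Since $a_1(S)\preceq a_2(S)$ in the first order for every $S$, we get $a_1(S)=a_2(S)=:a$.

Every other cluster $a'$ occurring in $[S]$ thus lies to the right of both lines, and
$$
\Re\lambda(u_{a'}-u_a)\ge\tfrac12|\lambda(u_{a'}-u_a)| .
$$
By Lemma \ref{estimates}(2), $Z(S)=Z_a(E)(1+O(\eta))$, where $E$ is the local simple object.
Hence $Z(S)$ lies in the open half-plane of phases $(\phi,\phi+1)$, and $(Z,\mathcal A_\phi)$ defines a stability condition $\sigma$ with $\PP(\phi,\phi+1]=\mathcal A_\phi$.

\emph{Step 3: continuity.} Let $\phi<\phi'<\phi+1$ be two cuts. The t-structures are nested, so $\mathcal A_{\phi'}$ is the tilt of $\mathcal A_\phi$ at a torsion pair.
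Torsion objects lie in both hearts, so their charges have phase greater than $\phi'$. Likewise the charges of torsion-free objects have phase at most $\phi'$.
The two classes are closed under quotients and subobjects respectively, so $\mathcal A_{\phi'}=\PP(\phi',\phi'+1]$.
Thus $\sigma$ is independent of the cut. For a fixed cut, $\mathcal A_\phi$ is locally constant in $(t,\lambda)$, so $\sigma$ is continuous.

\emph{Step 4: independence of $t_0$.} Fix $t$, and compare with the construction for $t_0=t$, in which all clusters are single points.
Choose $\arg\lambda$ so that the direction $0$ is good for the latter construction, and hence for both. Let $|\lambda|\to\infty$, and choose a common cut.
Shift the $N$ horizontal thimbles so that their Laplace phases lie in $(\phi,\phi+1)$. By (\ref{orth}) they belong to both hearts.
They form a full exceptional collection in which morphisms go from higher rays to lower rays and have large positive degree.
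So they generate the heart of a bounded t-structure, which must equal both hearts.
The two families agree at one value of $\lambda$, hence for all large $\lambda$ by (S1).
\end{proof}

\subsection{Proof of Theorem \ref{FS}}
For a Lefschetz section $g$, write $\lambda=e^x$ and identify $\DD(e^xW)$ with $\DD(W)$ by continuation in $x$.
Proposition \ref{glue} gives a family $\sigma_x$ for $\Re x\gg0$, with $\sigma_{x-2\pi\ii}=w^{-1}\sigma_x$.
Let $\rho(g)\in[-\infty,\infty)$ be the infimum of the $r$ for which it extends to $\Re x>r$, with central charge $\int e^{-\lambda W}\Omega$.
By (S1) the extension is unique and periodic in the same sense. It is also continuous in $g$ and in the triple, and $\rho$ is upper semicontinuous.
By construction $\rho(zg)=\rho(g)-\log|z|$ for $z\in\C^\times$. We must show that $\rho(g)=-\infty$.

We claim that $\rho(g+th)$ is subharmonic, or identically $-\infty$, on the Lefschetz locus.
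Let $\Delta$ be a closed disc in this locus and $p$ a polynomial with $\rho<\Re p$ on $\partial\Delta$.
Let $r_0$ be the infimum of the $r$ for which the family extends continuously over $\{t\in\Delta,\ \Re x\ge\Re p(t)+r\}$, and suppose that $r_0>0$.
Consider the discs
$$
x=p(t)+\zeta,\qquad r_0<\Re\zeta\le r_0+1,\quad0\le\Im\zeta\le2\pi .
$$
Their boundaries lie in a compact set over which the family exists. By Corollary \ref{maxp} they have a common support constant.
By (S1) the family extends beyond $r_0$, a contradiction. So $\rho\le\Re p$ on $\Delta$, proving the claim.

By Proposition \ref{glue}, $\rho(g+th)$ is bounded above near the finitely many exceptional points, so it extends subharmonically to $\C$.
Since $h$ is Lefschetz,
$$
\rho(g+th)=\rho(h+g/t)-\log|t|\longrightarrow-\infty\qquad(t\to\infty).
$$
By the maximum principle, $\rho(g+th)\equiv-\infty$. \qed

\section{Weil--Petersson geometry}\label{sec:WP}

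\subsection{Stability conditions from periods}
\begin{Thm}\label{main}
Let $(Y_b,D_b,\Omega_b)$, $b\in B$, be a family of triples. Each $\WW(U_b)$ has a stability condition $\sigma_b$ with central charge $Z(L)=\int_L\Omega_b$. Under the local identifications of (F1), $\sigma_b$ is holomorphic in $b$. In particular we obtain a map
$$
B\longrightarrow\Aut(\WW(U))\backslash\Stab(\WW(U))/\C .
$$
\end{Thm}
\begin{proof}
We use induction on $n$, and prove in addition:
\begin{itemize}
\item[($*$)] for each $b$ there are finitely many objects $G_j$ such that, for all $k\in\Z$, $\PP_b(\le k)$ lies in the extension closure of the $G_j[i]$ with $i\le k$.
\end{itemize}
For $n=0$ we declare each graded point to be stable, with its grading as phase.

Let $n\ge1$, and choose Lefschetz sections holomorphically near a point of $B$.
Theorem \ref{FS} gives a family $\sigma_x$, $x\in\C$, on $\DD(W)$, with monodromy $w$.
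Every class in $H_n(U,\{\Re W\gg0\})$ is represented by a semialgebraic chain on which $W$ stays within bounded distance of $\R_{\ge0}$, and $|\Omega|$ has finite integral over it.
By dominated convergence, $Z_x\to Z_\infty=\int\Omega$ as $\Re x\to-\infty$ with $|\Im x|\le\pi/2$. Rotating the chain gives the same in every horizontal strip.
The action of $w$ on $H_n(U,F_z)$ is quasi-unipotent, by the monodromy theorem for $H_{n-1}(F_z)$.
These two facts give the expansion in Definition \ref{regdeg}(2). So $\sigma_x$ is a regular degeneration.

We next show that $\KK$ consists of light objects.
Apply the induction hypothesis to the family $(F_z,z\Omega_z)$ over $|z|\gg0$, and put $x=-\log z$.
By regularity of the Gauss--Manin connection and the monodromy theorem, the central charge $Z^F_x(\gamma)=z\int_\gamma\Omega_z$ is a finite sum of terms $e^{\alpha x}x^jf(e^x)$ with $\alpha$ rational.
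Moving $\gamma$ along a ray sweeps out a semialgebraic chain in $Y$, so $\int^\infty|\int_\gamma\Omega_z|\,|dz|<\infty$. Hence all exponents that occur are positive.
For small $\beta>0$, Proposition \ref{sector}(2) therefore applies to the family rescaled by $e^{-\beta x}$. It yields
$$
\phi^+(\mu^kE)\le\phi^+(E)-2\beta k+C\qquad(0\ne E\in\WW(F_z),\ k\ge0).
$$
By (\ref{cup}) and ($*$), $w^k(\cup E)$ is an extension of objects $(\cup G_j)[i]$ with $i\le C_E-2\beta k$. So $\cup E$ is light, and hence so is every object of $\KK$.

By (F3) and Theorem \ref{limit}, we obtain a stability condition on $\WW(U)$, holomorphic in $(b,g)$.
Its central charge is $\int\Omega$ on thimbles. Their classes generate $H^n(U)$, and there is a homomorphism $H^n(U)\to K_0(\WW(U))$ which sends the dual class of any brane to its $K$-class \cite[Theorem 1.4]{Laz}. So $Z(L)=\int_L\Omega$ for all branes.
The Lefschetz locus is connected and the central charge does not depend on $g$. By (S1), neither does the stability condition. The local families therefore agree on overlaps.

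Finally, each $\sigma_x$ is at finite distance from a stability condition of Proposition \ref{glue}. By the last assertion of Theorem \ref{limit}, property ($*$) holds with the $G_j$ suitable shifts of the images of its simple objects.
\end{proof}

In particular, $\WW(U)$ has a bounded t-structure, so it is idempotent complete \cite{LC}.

\subsection{Weil--Petersson potential}
For a category with finite-dimensional $\Hom^*$, the definitions of \cite{FKY} are
$$
\mathfrak b(Z_1,Z_2)=\sum_{i,j}\chi^{i,j}Z_1(E_i)Z_2(E_j),\qquad K_\WP=-\log\big(\ii^{-n}\mathfrak b(Z,\overline Z)\big).
$$
Here $\{E_i\}$ is a basis of the numerical Grothendieck group and $(\chi^{i,j})$ is the inverse of the Euler matrix.
The locus $\Stab^+$ is cut out by $\mathfrak b(Z,Z)=0$ and $\ii^{-n}\mathfrak b(Z,\overline Z)>0$.

The category $\WW(U)$ has no Euler form, but only the inverse form is needed. We define $\mathfrak b$ by pulling charges back to $\DD(W)$, whose Euler form is unimodular.

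\begin{Thm}\label{WP}
For $n\ge1$, the stability conditions of Theorem \ref{main} lie in $\Stab^+$, and
$$
K_\WP(\sigma_b)=-\log\Big(\ii^{n^2}\int_{Y_b}\Omega_b\wedge\overline\Omega_b\Big).
$$
Suppose that the $Y_b$ are Calabi--Yau and that their Kodaira--Spencer map is injective. Then the local lifts $B\to\Stab^+/\C$ are immersions, and the complex Hessian of $K_\WP$ is the classical Weil--Petersson metric.
\end{Thm}
\begin{proof}
Let $T_j^-$ and $T_j^+$ be the thimbles over rays of opposite generic directions $\vartheta-\pi$ and $\vartheta$, graded by continuous rotation.
In Morse coordinates they are $\R^n$ and $\ii\R^n$. Hence
$$
\chi(T_i^-,T_j^+)=\delta_{ij},\qquad T_i^-\cdot T_j^+=(-1)^{n(n-1)/2}\delta_{ij}.
$$
For $\alpha,\beta\in H^n_c(U)$, the first identity and then Lefschetz duality give
$$
\mathfrak b(\alpha,\beta)=\sum_j\int_{T_j^+}\alpha\int_{T_j^-}\beta=(-1)^{n(n-1)/2}\int_U\beta\wedge\alpha=\ii^{n(n+1)}\int_U\alpha\wedge\beta .
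$$
Take $\alpha=\Omega$, and $\beta=\Omega$ or $\overline\Omega$. The last assertions follow because the classical Weil--Petersson metric has this potential and is positive definite.
\end{proof}

\begin{Ex}
Let $Y=\C/(\Z+\tau\Z)$, let $D$ be a point and let $\Omega=dz$. Then $K_\WP=-\log\Im\tau-\log2$, which is the potential found in \cite{FKY} for the mirror elliptic curve.
\end{Ex}

\section{Mirror Calabi--Yau hypersurfaces}\label{sec:mirror}

\subsection{Smoothing}
The mirror of an affine hypersurface is singular, so we need to carry stability conditions to a smoothing. We adapt Langton's elementary modifications \cite{Lan}.

\begin{Prop}\label{smooth}
Let $\mathcal X$ be flat and projective over $\C[[q]]$, with special fibre $j:X_0\hookrightarrow\mathcal X$ and generic fibre $X_K$. For $E\in\Db(\mathcal X)$ write $E_0=j^*E$.
A stability condition $(Z,\PP)$ on $\Db(X_0)$ induces one on $\Db(X_K)$, given by
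$$
Z(E_K)=Z(E_0),\qquad\PP_K(\phi)=\{E_K\mid E_0\in\PP(\phi)\}.
$$
This construction is continuous.
\end{Prop}
\begin{proof}
The class $[E_0]$ depends only on $E_K$, so the charge is well defined and the support property is inherited.
The module $\Hom(E,F)$ is finitely generated, and its reduction modulo $q$ embeds in $\Hom(E_0,F_0)$. This gives the Hom-vanishing.
It remains to show that $E_K$ has an HN filtration with phases in $[\phi^-(E_0),\phi^+(E_0)]$, which also gives continuity.
We use lexicographic induction on the pair $(m(E_0),\phi^+(E_0)-\phi^-(E_0))$, whose values are well ordered by (S2).

Suppose that $E_0$ is not semistable. Choose $\phi$ strictly between its extreme phases, such that no nonzero charge lies on $\R e^{\ii\pi\phi}$.
Let $A\to E_0\to G$ be the truncation at $\phi$, and let $E'$ be the fibre of $E\to j_*G$. Then $E'_K=E_K$, and there is a triangle
$$
G\longrightarrow E_0'\longrightarrow A\xrightarrow{\ f\ }G[1].
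$$
So the interval of phases does not grow, and $m(E'_0)\le m(E_0)$ by the triangle inequality for mass \cite[Proposition 3.3]{Ike}.
Iterate, obtaining $\cdots\to E''\to E'\to E$. By induction we may assume that the mass and the extreme phases never change.

Take cohomology with respect to the heart $\PP(\phi,\phi+1]$. If $f\ne0$, then $H^0(A)\to H^1(G)$ is nonzero, and $\sum_i\Im(e^{-\ii\pi\phi}Z(H^i(E_0)))$ strictly decreases. This sum takes finitely many values, as the mass is fixed.
So we may assume that $f=0$ at every step. The tower of special fibres is then pro-isomorphic to $A$.

The functor $j^*$ commutes with homotopy limits of quasi-coherent complexes, because $j_*j^*$ is the cone of $q$. So the limit of the tower has special fibre $A$, and its reductions modulo the powers of $q$ are bounded and coherent.
By Grothendieck's existence theorem for complexes \cite[Section 8.5]{Lur}, there is a morphism $F\to E$ in $\Db(\mathcal X)$ with special fibre $A\to E_0$.
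The induction hypothesis applies to $F$ and to the cone, and we concatenate their filtrations.
\end{proof}

\subsection{Hypersurfaces in toric Fano varieties}
Let $P$ be a smooth toric Fano variety of dimension $n+1\ge2$, and let $\Delta$ be the convex hull of the primitive generators of its fan.
Let $B$ be the space of Laurent polynomials $f$ with Newton polytope $\Delta$ whose zero locus $U_f\subset\TT=(\C^\times)^{n+1}$ is smooth. The proper faces of $\Delta$ are unimodular simplices, so these $f$ are nondegenerate.
The $U_f$ are the affine parts of Batyrev's mirror manifolds.
Since $0$ is interior to $\Delta$, the form
$$
\Omega_f=\mathrm{Res}\,\frac{dz_0\cdots dz_n}{z_0\cdots z_nf}
$$
extends holomorphically to the closure of $U_f$ in a toric resolution. We thus have a family of triples over $B$.

\begin{Thm}\label{toric}
Let $X\subset P$ be a very general anticanonical hypersurface. There is a holomorphic map from the universal cover of $B$ to $\Stab^+(\Db(X))$, whose central charges are periods of $\Omega_f$, such that
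$$
K_\WP=-\log\Big(\ii^{n^2}\int_{U_f}\Omega_f\wedge\overline\Omega_f\Big).
$$
The lattice $\Lambda$ is the image of $K_0(X)\to K_0(P)$. For odd $n$ it is the whole numerical Grothendieck group.
\end{Thm}
\begin{proof}
Let $X_0\subset P$ be the toric boundary, with equation $s_0$.
By Gammage and Shende \cite{GS} (see also \cite{GHHPS}), the idempotent completions of $\WW(U_f)$ and of the category of $\TT$ stopped at $U_f$ are $\Db(X_0)$ and $\Db(P)$, and $\cup$ corresponds to pushforward. Passing to opposite categories is harmless, by Grothendieck duality.
So Theorem \ref{main} gives a holomorphic family on $\Db(X_0)$ over the universal cover of $B$.

Let $V=\operatorname{rank}K_0(P)$, the normalized volume of $\Delta$.
By the localization sequence, the map $K_0(\Db(X_0))\to K_0(P)$ has image of rank $V-1$ and kernel of rank $n+1$.
The group $H^n(U_f)$ has rank $V+n$ and contains $H^n(\TT)$, of rank $n+1$ \cite{DK}.
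Hence the surjection $H^n(U_f)\to K_0(\Db(X_0))$ of \cite{Laz} is a rational isomorphism.
By the version of that result with stops, the $K$-class of $\cup L$ depends only on the image of $[L]$ in $H^{n+1}(\TT,U_f)$. So the kernel above is rationally $H^n(\TT)$.
This space is spanned by logarithmic $n$-forms, which pair to zero with $\Omega_f$. Therefore
$$
Z_f=\chi(\alpha_f|_{X_0},-)\qquad\text{for some }\alpha_f\in K_0(P)_\C .
$$

Let $h$ be an anticanonical section whose coefficients are algebraically independent over $\mathbb Q$. Apply Proposition \ref{smooth} to $\{s_0+qh=0\}$ over each ring $\C[[q^{1/k}]]$.
Base change preserves special fibres, hence semistable objects. So we obtain a holomorphic family on $\Db(X_{\overline K})$.
If the coefficients of $X$ are algebraically independent over $\mathbb Q$, there is a field isomorphism $\overline K\cong\C$ carrying $X_{\overline K}$ to $X$. This gives the family on $\Db(X)$.
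Its central charge is $\chi(\alpha_f|_X,-)$, and the support property passes to the quotient lattice $\Lambda$. The assertion for odd $n$ follows from the Lefschetz theorems.

It remains to compare the two forms $\mathfrak b$. In general, if $Z_1=\chi(\alpha,-)$, then $\mathfrak b(Z_1,Z_2)=Z_2(\alpha)$.
Let $Q:\DD(W)\to\Db(X_0)$ be the quotient functor for a Lefschetz section on $U_f$. For a perfect complex $E$ on $X_0$, the functor $\Hom^*(E,Q(-))$ is finite-dimensional. Since $\DD(W)$ has a full exceptional collection, the functor is represented by an object $E'$. This object is left orthogonal to $\KK$, so $QE'\cong E$.
Therefore, for $Z'=Z_f$ or $\overline{Z}_f$,
$$
\mathfrak b_{\WW(U_f)}(Z_f,Z')=Z'(\alpha_f|_{X_0})=Z'(\alpha_f|_X)=\mathfrak b_X(Z_f,Z').
$$
Theorem \ref{WP} completes the proof.
\end{proof}

Two questions are suggested by these results. The first is whether the monodromy autoequivalences of $\Db(X_0)$ deform to $X$, which would make the map of Theorem \ref{toric} descend to the double quotient.
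The second concerns a closed Calabi--Yau manifold $Y$. Its Fukaya category is expected to arise from a formal deformation of $\WW(Y\setminus D)$, and an analogue of Proposition \ref{smooth} should then carry Theorem \ref{main} over to $Y$ itself.

\end{document}
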